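\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Rem}[Cor]{Remark}

\def\C{{\mathbb C}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\cO{{\mathcal O}} \def\cZ{{\mathcal Z}} \def\cJ{{\mathcal J}}
\def\an{{\mathrm{an}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Uniform Chabauty Bounds for Symmetric Powers of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve of genus $g$ over a number field $K$, whose Jacobian has Mordell--Weil rank at most $g-3d$. We prove that the number of $K$-rational points of the $d$-th symmetric power of $C$ outside the anomalous locus is bounded by a polynomial in $g$ that depends only on $d$ and $[K:\Q]$. No assumption is made on the reduction of $C$. For $d=1$ this is a theorem of Katz, Rabinoff and Zureick-Brown. For $d\ge2$ the known bounds were conditional, or depended on the curve, or had an unspecified dependence on $g$.

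The proof rests on a zero estimate for systems of $p$-adic abelian integrals in several variables that requires no tropical transversality. We derive it from a Rolle lemma on Berkovich curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Throughout the paper $C$ is a smooth, projective, geometrically integral curve of genus $g\ge3$, with Jacobian $J$ and symmetric powers $C^{(d)}$. Suppose that $C$ is defined over a number field $K$, and let $r$ be the rank of $J(K)$. The method of Chabauty and Coleman \cite{Coleman} leads to three counting problems:
\begin{enumerate}
\item[I.] Estimate the number of $K$-rational points of $C$.
\item[II.] Estimate the number of points of degree $d$ on $C$, or more generally of points of $C^{(d)}(K)$, after discarding the families imposed by geometry.
\item[III.] Estimate the number of isolated common zeros of $p$-adic abelian integrals $\sum_{j=1}^d\int^{x_j}\omega$ on a product of discs and annuli in $C^d$.
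\end{enumerate}
When $r$ is small compared with $g$, one hopes for a bound of the form
\begin{equation}\label{eq:shape}
c\cdot g^{\kappa},
\end{equation}
with $c$ and $\kappa$ independent of the curve, and in particular of its height and its reduction.

For problem I and $r\le g-3$, such a bound was found by Stoll \cite{Stoll} for hyperelliptic curves, and by Katz, Rabinoff and Zureick-Brown \cite{KRZB} for all curves, with $\kappa=2$. Yu, Yuan and Zhou \cite{YYZ} have since given an explicit bound in every rank.

For problem II much less is known. Finiteness is due to Faltings \cite{Faltings}. The uniform Mordell--Lang theorem of Gao, Ge and K\"uhne \cite{GGK} gives a bound $c(g)^{r+1}$ with an unspecified function $c(g)$. Park \cite{Park} approached the problem through Chabauty's method at a prime of good reduction, and Vemulapalli and Wang \cite{VW} sought a bound \eqref{eq:shape} for $d=2$. Both results are conditional, as explained by Gunther and Morrow \cite{GM}. See \S\ref{sec:comparison} for a fuller comparison.

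The obstacle is problem III. Newton polytopes count the zeros of a system of power series when the associated tropical hypersurfaces meet properly, and there is no reason for the Chabauty equations to have this property. We solve problem III without any such hypothesis, and deduce a bound \eqref{eq:shape} for problem II for every $d$.

Our approach is to eliminate the integrals one at a time, as in Khovanskii's theory of fewnomials \cite{Khovanskii} and Gabrielov's local complex version of it \cite{Gabrielov}. Each step trades an integral for a Jacobian determinant and for a hyperplane section. As in \cite[\S3]{Binyamini}, we keep track of these two terms separately. The new ingredient is a Rolle lemma that allows this step to be carried out over $\C_p$, in spite of wild ramification and on annuli of arbitrary modulus.

\subsection{Statement of the main result}

We first describe the points that have to be discarded. We identify points of $C^{(d)}$ with effective divisors of degree $d$.

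\begin{Def}\label{def:exc}
Let $m\ge0$. A point $D\in C^{(d)}$ is \emph{$m$-exceptional} if, over an algebraically closed extension of the ground field, there is an abelian subvariety $B\subset J$, possibly zero, such that
\[
\dim_D\{D'\in C^{(d)}:[D'-D]\in B\}>\max(0,\dim B-m).
\]
\end{Def}

The choice $B=0$ shows that divisors moving in a linear system are exceptional. The choice $B=J$ shows that every point is $m$-exceptional when $m>g-d$. If $m\le g-d$, an $m$-exceptional divisor either moves in a linear system or maps to the anomalous locus of the image $W_d\subset J$ of $C^{(d)}$. That locus is a proper closed subset of $W_d$ by a theorem of R\'emond \cite{Remond09}; this fact is not used in the proofs. Put
\[
\kappa(d):=d\,(2^{d-1}+1),
\]
so that $\kappa(1)=2$, $\kappa(2)=6$ and $\kappa(3)=15$. All constants $c(\cdot)$ below are effectively computable from the indicated arguments, and may change from one statement to the next.

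\begin{Thm}\label{thm:main}
Let $C$ be defined over a number field $K$, and let $r$ be the rank of $J(K)$.
\begin{enumerate}
\item If $r\le g-3d$, the number of points of $C^{(d)}(K)$ that are not $(r+2d)$-exceptional is at most
\[
c(d,[K:\Q])\cdot g^{\kappa(d)}.
\]
\item If $r\le g-d$ and $C$ has good reduction at a place above $p$, the number of points of $C^{(d)}(K)$ that are not $r$-exceptional is at most
\[
c(d,p,[K:\Q])\cdot g^{\kappa(d)}.
\]
\end{enumerate}
\end{Thm}

In two common situations the exceptional points can be removed from the statement.

\begin{Cor}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, let $N=c(d,[K:\Q])\,g^{\kappa(d)}$.
\begin{enumerate}
\item If $J$ is geometrically simple and $r\le g-3d$, then at most $N$ divisors $D\in C^{(d)}(K)$ satisfy $h^0(D)=1$. In particular, $C$ has at most $N$ isolated closed points of degree $d$.
\item If the geometric gonality of $C$ exceeds $d(r+2d+1)$, then $\#C^{(d)}(K)\le N$. In particular, $C$ has at most $N$ closed points of degree $d$.
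\end{enumerate}
\end{Cor}

We turn to problem III, and take $C$ over $\C_p$, with $|p|=1/p$. A \emph{cell} is an open subset $A$ of the Berkovich space $C^\an$, together with an isomorphism $z$ from $A$ onto the disc $\{|z|<1\}$ or onto an annulus $\{|\alpha|<|z|<1\}$, where $0<|\alpha|<1$. A \emph{box} is a product of cells $U=A_1\times\dots\times A_d$, with projections $\pi_j$.

Let $Z_1,Z_2,\dots$ be the list consisting of the coordinates $z_j$ and, for those $A_j$ that are annuli, the functions $\alpha_j/z_j$. For $\delta>0$ put
\[
U(\delta):=\{\max\nolimits_l|Z_l|<p^{-\delta}\}.
\]
An \emph{integral} on $U$ is an analytic function $G$ such that $dG=\sum_j\pi_j^*\omega_j$ for some $\omega_j\in H^0(C,\Omega^1)$.

\begin{Thm}\label{thm:zeros}
Let $U\subset(C^d)^\an$ be a box and let $0<\delta\le1$. The common zero locus of any set of integrals on $U$ has at most
\[
c(d,\delta)\cdot g^{d\,2^{d-1}}
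\]
isolated points in $U(\delta)$.
\end{Thm}

The constant does not depend on $p$, on the curve, or on the moduli of the annuli.

\subsection{Structure of this paper}

In \S\ref{sec:background} we recall what we need about analytic curves, Stoll's covering by discs and annuli, and Ax's transcendence theorem. In \S\ref{sec:zero} we prove the Rolle lemma and Theorem~\ref{thm:zeros}. In \S\ref{sec:applications} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main}, treat torsion points, and compare with earlier work. An elementary growth lemma used in \S\ref{sec:zero} is proved in \S\ref{sec:growth}.

\section{Background}\label{sec:background}

\subsection{Slopes on analytic curves}

Real logarithms are taken to base $p$ unless indicated otherwise, so that $\log|\C_p^\times|=\Q$. We write $|k|_\infty$ for the ordinary absolute value of an integer $k$. Thus $|k|\ge1/|k|_\infty$ for $k\ne0$.

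An \emph{analytic curve} is a smooth (hence boundaryless), separated, $\sigma$-compact Berkovich space $\Gamma$ of pure dimension one over $\C_p$. Zeros and solutions of equations always mean $\C_p$-points. We use the following standard facts \cite{BPR,Ducros,Thuillier}, in which $u$ is a meromorphic function that does not vanish identically on any component.
\begin{enumerate}
\item[(a)] Segments consisting of points of types 2 and 3 carry a canonical metric. The function $\log|u|$ is locally constant outside a locally finite graph. It is piecewise affine with integer slopes along segments, and its outgoing slopes at any point of type 2 or 3 sum to zero.
\item[(b)] If $\log|u(y)|\in\R\setminus\Q$, then $y$ has type 3. A point $y$ of type 3 has arbitrarily small neighborhoods that are open annuli with $y$ on the skeleton. If $t$ is a coordinate on a small such annulus, then $\log|t(y)|\notin\Q$ and
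\[
u=\sum_k u_kt^k,\qquad |u(y)|=\max_k|u_k|\,|t(y)|^k.
\]
The maximum is attained at a single index, denoted $\ord_yu$. It is the slope of $\log|u|$ in the direction of increasing $|t|$.
\item[(c)] Let $W$ be a compact analytic domain whose boundary consists of finitely many points $y$ of type 3, near which $W$ is given by $|t|\le|t(y)|$. If $u$ is analytic, it has $\sum_y\ord_yu$ zeros in $W$, counted with multiplicity.
\end{enumerate}
At a point $y$ of type 3 put $\theta=t\,\frac{d}{dt}$. It is immediate from (b) that
\begin{equation}\label{eq:logder}
|\theta u(y)|\le|u(y)|,\qquad |u(y)|\le|\ord_yu|_\infty\,|\theta u(y)|\quad\text{if }\ord_yu\ne0.
\end{equation}

The \emph{valency} of a meromorphic function $u$ is the supremum, over $c\in\C_p$, of the number of isolated solutions of $u=c$ counted with multiplicity. Isolated solutions persist under small changes of $c$. Hence any countable set of values $c$ may be ignored when bounding the valency. We also put
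\[
r_u(y):=\inf_{c\in\C_p}|(u-c)(y)|.
\]

\begin{Lem}\label{lem:ord}
Let $u$ be meromorphic on $\Gamma$, of valency at most $M$.
\begin{enumerate}
\item If $|u|$ takes the same nonzero value at distinct points $y_1,\dots,y_s$ of type 3, then $\sum_i|\ord_{y_i}u|_\infty\le M$.
\item If $u$ is not constant near a point $y$ of type 3, then
\[
r_u(y)/M\le|\theta u(y)|\le r_u(y).
\]
\item Let $\Gamma$ be connected. Along any segment of points of types 2 and 3, the function $\log|u|$ is $M$-Lipschitz if $u\not\equiv0$, and $\log r_u$ is $M$-Lipschitz if $u$ is not constant.
\end{enumerate}
\end{Lem}

\begin{proof}
If $\ord_{y_i}u\ne0$, then $u$ maps a small annulus around $y_i$, with degree $|\ord_{y_i}u|_\infty$, onto an annulus around the circle of radius $|u(y_i)|$. Choose these small annuli disjoint, and take a value $c$ lying in all their images. This gives (1).

In the notation of (b) we have $r_u(y)=|(u-u_0)(y)|$. The order of $u-u_0$ at $y$ is nonzero, and has size at most $M$ by (1). Thus (2) follows from \eqref{eq:logder}.

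Points of type 3 are dense in any segment, so by (1) each function $\log|u-c|$ with $u\not\equiv c$ has slopes of size at most $M$. For nonconstant $u$, the infimum $\log r_u$ of these functions is finite at points of type 3. It is therefore $M$-Lipschitz as well.
\end{proof}

\subsection{Abelian integrals on discs and annuli}

Let $L\subset\C_p$ be a finite extension of $\Q_p$ whose residue field has $q$ elements, and let $C$ be defined over $L$. We write $\log_J\colon J(L)\to\Lie J$ for the abelian logarithm, and identify $H^0(C,\Omega^1)$ with the dual of $\Lie J$.

\begin{Prop}[Stoll {\cite[Propositions 5.3 and 7.3]{Stoll}}; see also {\cite[\S3]{KRZB}}]\label{prop:stoll}
The set $C(L)$ is covered by at most $8qg$ cells for which $z$ and $\alpha$ are defined over $L$. For each of these cells $A$ there is a subspace $V_A\subset H^0(C,\Omega^1)$ such that every $\omega\in V_A$ has an analytic primitive $F$ on $A$ satisfying
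\[
F(y)-F(x)=\langle\omega,\log_J[y-x]\rangle\qquad(x,y\in A(L)).
\]
The codimension of $V_A$ is $0$ if $A$ is a disc, and at most $2$ if $A$ is an annulus.
\end{Prop}

Stoll's count is at most $(5q+2)(g-1)-3q(t-1)$ discs and $2g-3+t$ annuli, for some $0\le t\le g$; we have rounded it up. If $C$ has good reduction, we use the residue discs instead. There are at most $q+1+2g\sqrt q\le8qg$ of them, and no annuli are needed.

\subsection{Ax's theorem}

Let $B$ be an abelian variety over an algebraically closed field $F$ of characteristic zero, and let $\beta\in B(F[[T]])$ with $\beta(0)=0$. The formal logarithm of $\beta$ is the element $\lambda\in\Lie B\otimes TF[[T]]$ such that $d\langle\omega,\lambda\rangle=\beta^*\omega$ for all invariant forms $\omega$.

\begin{Prop}[Ax \cite{Ax}; see also {\cite[Theorem 3.8]{Kirby}}]\label{prop:ax}
If $B\ne0$ and $\beta$ lies in no proper abelian subvariety of $B$, then
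\[
\trdeg_FF(\beta,\lambda)\ge\dim B+1.
\]
\end{Prop}

\section{The zero estimate}\label{sec:zero}

\subsection{A Rolle lemma}

On a disc, versions of Rolle's theorem over $\C_p$ are well known; see \cite{Baldassarri}. We need one for an arbitrary analytic curve, whose genus and reduction are unknown. The hypotheses may therefore involve only numbers of solutions of equations.

\begin{Lem}\label{lem:rolle}
Let $Z_1,\dots,Z_N$ be analytic functions on an analytic curve $\Gamma$, and put $\rho=\max_l\log|Z_l|$. Let $\sigma\in\R$ be such that $\Gamma_s:=\{\rho\le s\}$ is compact for every $s<\sigma$. Let $f$ be an analytic function that is nonconstant on every component, and suppose that
\[
df=h\,du
\]
with $h$ and $u$ meromorphic. Assume that, for some $S,M\ge1$,
\begin{enumerate}
\item the sum of the valencies of the $Z_l$ is at most $S$;
\item $h$ and $u$ have valency at most $M$ on each connected component of $\Gamma$.
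\end{enumerate}
Then for $0<\delta\le1$, the number of zeros of $f$ in $\Gamma_{\sigma-\delta}$ is at most
\[
4SM+\frac{8S}{\delta}\log_2\frac{128SM}{\delta}.
\]
\end{Lem}

\begin{proof}
For irrational $s<\sigma$, let $n_c(s)$ be the number of zeros of $f-c$ in $\Gamma_s$, counted with multiplicity, and put
\[
\nu(s):=\max\bigl(1,\ \sup\nolimits_{c\in\C_p}n_c(s)\bigr).
\]
This function is nondecreasing. We will show that it is finite, and that for all irrational $a<b<\sigma$,
\begin{equation}\label{eq:growth}
\nu(a)\le2SM+\frac{S}{b-a}\log_2\bigl(M\nu(b)\bigr).
\end{equation}
The result then follows from Lemma~\ref{lem:growth}.

\smallskip
\emph{Step 1: the level sets.} Let $s<\sigma$ be irrational and let $\rho(y)=s$. Then $y$ has type 3. Choose $l$ with $\log|Z_l(y)|=s$. Since $s$ is irrational, $\ord_yZ_l\ne0$, and we orient the coordinate $t$ so that $n_y:=\ord_yZ_l>0$. Any other $Z_{l'}$ with the same absolute value at $y$ has the same order, so $\rho=\log|Z_l|$ near $y$. Applying Lemma~\ref{lem:ord}(1) to each $Z_l$ gives
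\begin{equation}\label{eq:flux}
\sum_{\rho(y)=s}n_y\le S.
\end{equation}
In particular the boundary $\rho^{-1}(s)$ of $\Gamma_s$ is finite, and by (c),
\begin{equation}\label{eq:argument}
n_c(s)=\sum_{\rho(y)=s}\ord_y(f-c).
\end{equation}
As $c$ varies, each summand takes at most two values. Hence $\nu(s)$ is finite.

\smallskip
\emph{Step 2: a system of paths.} Fix irrational $a<b<\sigma$. By (a), the points of the compact set $\rho^{-1}[a,b]$ at which $\rho$ is not locally constant form a finite graph $\Sigma$, consisting of points of types 2 and 3. Subdivide $\Sigma$ so that $\rho$ is affine on each edge $e$. Orient $e$ in the direction of increasing $\rho$, and let $n_e\ge1$ be the slope of $\rho$ on it.

Let $y$ be a vertex with $a<\rho(y)<b$, and choose $l$ with $\rho(y)=\log|Z_l(y)|$. Each outgoing slope of $\rho$ at $y$ is at least the corresponding slope of $\log|Z_l|$, and the latter slopes sum to zero. So the sum of $n_e$ over the edges leaving $y$ is at least the sum over the edges entering $y$.

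Replace each edge $e$ by $n_e$ parallel copies. At each such vertex, match the entering copies injectively with leaving copies. This produces paths
\[
\gamma_i\colon[a_i,b]\to\Sigma,\qquad a\le a_i<b,\qquad\rho(\gamma_i(s))=s,
\]
such that exactly $n_e$ of them pass through each edge $e$. All of them end at level $b$, so by \eqref{eq:flux} there are at most $S$ paths. On $e$ they move with speed $1/n_e\le1$.

Fix $c\in\C_p$ and put $\phi_i(s)=\log|(f-c)(\gamma_i(s))|$. These functions are continuous and piecewise affine. At an irrational $s$, with $y=\gamma_i(s)$, we have $\phi_i'(s)=\ord_y(f-c)/n_y$. By \eqref{eq:argument}, the sum of $\phi_i'(s)$ over the paths defined at $s$ equals $n_c(s)$. Integrating, we obtain
\begin{equation}\label{eq:jensen}
(b-a)\,n_c(a)\le\int_a^bn_c(s)\,ds=\sum_i\bigl(\phi_i(b)-\phi_i(a_i)\bigr).
\end{equation}

\smallskip
\emph{Step 3: the increase along one path.} Fix $i$ and put
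\[
\psi(s)=\log|h(\gamma_i(s))|+\log r_u(\gamma_i(s)).
\]
Since $df\not\equiv0$ on every component, $h\not\equiv0$ and $u$ is nonconstant there. By Lemma~\ref{lem:ord}(3), $\psi$ is $2M$-Lipschitz.

Let $s\in(a_i,b)$ be irrational and let $y=\gamma_i(s)$. From $\theta f=h\,\theta u$ and Lemma~\ref{lem:ord}(2) we get
\[
\psi(s)-\log M\le\log|\theta f(y)|\le\psi(s).
\]
The function $f-c$ has valency at most $\nu(b)$ on the open curve $\{\rho<b\}$, so $|\ord_y(f-c)|_\infty\le\nu(b)$ by Lemma~\ref{lem:ord}(1). Now \eqref{eq:logder}, applied to $f-c$, gives
\begin{align}
\phi_i(s)&\ge\psi(s)-\log M,\label{eq:lower}\\
\phi_i(s)&\le\psi(s)+\log\nu(b)\qquad\text{if }\phi_i'(s)\ne0.\label{eq:upper}
\end{align}
By continuity, \eqref{eq:lower} holds on all of $[a_i,b]$.

Suppose that $\phi_i$ is not constant, and let $s^*>a_i$ be the least number such that $\phi_i$ is constant on $[s^*,b]$. Then $\phi_i'\ne0$ immediately to the left of $s^*$. So the inequality in \eqref{eq:upper} holds at $s^*$ by continuity, and
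\begin{align*}
\phi_i(b)=\phi_i(s^*)&\le\psi(s^*)+\log\nu(b)\\
&\le\psi(a_i)+2M(b-a)+\log\nu(b)\\
&\le\phi_i(a_i)+2M(b-a)+\log\bigl(M\nu(b)\bigr).
\end{align*}
The resulting bound for $\phi_i(b)-\phi_i(a_i)$ is trivially true when $\phi_i$ is constant. Insert it into \eqref{eq:jensen}, take the supremum over $c$, and use $\log x\le\log_2x$ for $x\ge1$. This proves \eqref{eq:growth}.
\end{proof}

\subsection{Eliminating the integrals}

Let $U=A_1\times\dots\times A_n$ be a box. We first choose a point $\infty\in C(\C_p)$ outside all the cells. Such a point exists. Indeed, since $g\ge2$, the space $C^\an$ has a point $y$ of type 2 that has positive genus or is a branch point of the minimal skeleton. No cell contains $y$, so each cell lies in one of the infinitely many components of $C^\an\setminus\{y\}$.

Let $R_\Delta$ be the linear span of the products $v_1(x_1)\cdots v_n(x_n)$ with $v_j\in H^0(C,\cO(\Delta\infty))$. Its elements are analytic on $U$, and $R_\Delta R_{\Delta'}\subset R_{\Delta+\Delta'}$. A common zero of $n$ analytic functions on $U$ is \emph{nondegenerate} if their differentials are independent there. Define
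\[
E(k,m):=2^km+k\,2^{k-1},
\]
so that
\begin{equation}\label{eq:recursion}
E(0,m)=m,\qquad E(k,m)=E(k-1,m)+E(k-1,m+1).
\end{equation}

\begin{Prop}\label{prop:induction}
Let $n=k+m$, $\Delta\ge2g+1$ and $0<\delta\le1$. Let $f_1,\dots,f_m\in R_\Delta$, and let $f_{m+1},\dots,f_n$ be integrals on $U$. Then $f_1,\dots,f_n$ have at most
\[
c(k,m,\delta)\,\Delta^{E(k,m)}
\]
nondegenerate common zeros in $U(\delta)$.
\end{Prop}

\begin{proof}
We argue by induction on $k$, for all $m$, $\Delta$ and $\delta$ simultaneously. We allow $n=0$, in which case $U$ is a point. If $k=0$, the $f_i$ are sections of the very ample bundle $\cO(\Delta\infty)^{\boxtimes n}$ on $C^n$, and B\'ezout's theorem gives the bound $n!\,\Delta^n$.

Let $k\ge1$, put $f=f_n$, and let $\cZ\subset U(\delta)$ be a finite set of nondegenerate common zeros. We bound $\#\cZ$ by applying Lemma~\ref{lem:rolle} to $f$ on the curve cut out by the other equations.

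\smallskip
\emph{The curve.} Put
\[
Y=\{f_1=\dots=f_{n-1}=0\}\cap U(\delta/2),\qquad\Theta=df_1\wedge\dots\wedge df_{n-1}.
\]
Near each point of $\cZ$, the space $Y$ is a smooth curve on which $f$ is a local coordinate. Let $\Gamma$ be the normalization of the union of the irreducible components of $Y$ that meet $\cZ$. It is an analytic curve, finite over $U(\delta/2)$, and $f$ is nonconstant on each of its components. With the functions $Z_l$ of the box and $\sigma=-\delta/2$, the sets $\Gamma_s$ are compact for $s<\sigma$.

Let $\Gamma^\circ\subset\Gamma$ be the set where $\Theta$, viewed as a form on $U$, does not vanish. Its complement is discrete, hence countable. The map $\Gamma^\circ\to Y$ is an open immersion.

\smallskip
\emph{The coordinates.} For $c$ outside a countable set, all solutions of $z_j=c$ on $\Gamma$ are simple and lie in $\Gamma^\circ$. They are then nondegenerate common zeros of the restrictions of $f_1,\dots,f_{n-1}$ to the slice $\{z_j=c\}$. This slice is a box of dimension $n-1$, and the restricted system consists of $m$ algebraic equations of degree $\Delta$ and $k-1$ integrals. The induction hypothesis therefore bounds the valency of $z_j$, and with it that of $\alpha_j/z_j$. Hypothesis (1) of Lemma~\ref{lem:rolle} holds with
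\[
S=2n\,c(k-1,m,\delta/2)\,\Delta^{E(k-1,m)}.
\]

\smallskip
\emph{The derivative.} The bundle $T_C(4g\infty)$ has degree $2g+2$ and so has no base points. Choose a section $\partial$ that does not vanish at any coordinate of any point of $\cZ$. Let $\partial_j$ be this vector field acting on the $j$-th factor.

Since $4g+1\le2\Delta$, we have $\partial_jR_\Delta\subset R_{3\Delta}$. We also have $\partial_jG\in R_{3\Delta}$ for every integral $G$, because $\omega(\partial)\in H^0(C,\cO(4g\infty))$ for a regular differential $\omega$. Hence, if $v$ is an integral or an element of $R_\Delta$, then
\[
\cJ(v):=(\Theta\wedge dv)(\partial_1,\dots,\partial_n)\in R_{3n\Delta}.
\]
The derivation $\cJ$ is a vector field tangent to $Y$, and it does not vanish at the points of $\cZ$.

Fix a nonconstant $\tau\in H^0(C,\cO(\Delta\infty))$. On each component $\Gamma'$ of $\Gamma$, choose $j$ such that $\pi_j$ is nonconstant on $\Gamma'$, and put
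\[
u=\tau\circ\pi_j,\qquad P=\cJ(f),\qquad Q=\cJ(u),\qquad h=P/Q.
\]
Then $Q\not\equiv0$ on $\Gamma'$, and $df=h\,du$ there.

For $c$ outside a countable set, all solutions of $h=c$ on $\Gamma'$ are simple, lie in $\Gamma^\circ$, and satisfy $Q\ne0$. They are then nondegenerate common zeros of
\[
f_1,\dots,f_{n-1},\ P-cQ
\]
in $U(\delta/2)$. This system consists of $m+1$ elements of $R_{3n\Delta}$ and $k-1$ integrals. The same argument applies to the equation $u=c$, with $u-c$ in place of $P-cQ$. By induction, hypothesis (2) of Lemma~\ref{lem:rolle} holds with
\[
M=c(k-1,m+1,\delta/2)\,(3n\Delta)^{E(k-1,m+1)}.
\]

\smallskip
\emph{Conclusion.} After enlarging the constant in $M$, we may assume that $S\le M$. The points of $\cZ$ lift to distinct zeros of $f$ in $\Gamma_{\sigma-\delta/2}$. Lemma~\ref{lem:rolle}, applied with $\delta/2$, gives
\[
\#\cZ\le4SM+\frac{16S}{\delta}\log_2\frac{256M^2}{\delta}\le c(\delta)\,SM.
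\]
By \eqref{eq:recursion}, this is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
Let $\cZ\subset U(\delta)$ be a finite set of isolated points of the common zero locus. At each point of $\cZ$, the given integrals generate an ideal of finite colength in a regular local ring of dimension $d$. Hence $d$ generic linear combinations $G_1,\dots,G_d$ of them still have isolated common zeros at the points of $\cZ$.

There are then disjoint neighborhoods of these points in $U(\delta)$, each of which is mapped by $G=(G_1,\dots,G_d)$ finitely and surjectively onto the same small polydisc around $0$. In characteristic zero these maps are generically \'etale. So for a suitable small $c\in\C_p^d$, the integrals $G_i-c_i$ have a nondegenerate common zero in each of the neighborhoods. Now apply Proposition~\ref{prop:induction} with $k=d$, $m=0$ and $\Delta=2g+1$, noting that $E(d,0)=d\,2^{d-1}$.
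\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Rational points of symmetric powers}

Theorem~\ref{thm:main} is a consequence of the following local statement. The use of Ax's theorem to control positive-dimensional components of a Chabauty locus is not new; see for instance \cite{Dogra}.

\begin{Thm}\label{thm:local}
Let $C$ be defined over a finite extension $k$ of $\Q_p$. Let $\Lambda\subset J(k)$ be a subgroup of rank $r$, and let $D_0$ be a $k$-rational divisor of degree $d$. Put $m=r$ if $C$ has good reduction, and $m=r+2d$ otherwise. Then the number of $D\in C^{(d)}(k)$ that satisfy $[D-D_0]\in\Lambda$ and are not $m$-exceptional is at most
\[
c(d,p,[k:\Q_p])\cdot g^{\kappa(d)}.
\]
\end{Thm}

\begin{proof}
Let $L$ be the compositum of the finitely many extensions of $k$ of degree at most $d$. Its degree is effectively bounded in terms of $d$, $p$ and $[k:\Q_p]$. Hence so are its ramification index $e$ over $\Q_p$ and the size $q$ of its residue field.

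For each divisor $D$ being counted, choose a lift $x=(x_1,\dots,x_d)\in C(L)^d$ with $D=x_1+\dots+x_d$. By Proposition~\ref{prop:stoll}, the lifts lie in at most $(8qg)^d$ boxes defined over $L$. On an $L$-point of such a box $U$, each $Z_l$ takes a value in $L$ of absolute value less than $1$. The point therefore lies in $U(\delta)$ for $\delta=1/(2e)$. Since $\kappa(d)=d+d\,2^{d-1}$, it suffices to show that the lifts in a given box $U=A_1\times\dots\times A_d$ are isolated common zeros of a set of integrals. Theorem~\ref{thm:zeros} then finishes the proof.

Suppose that $U$ contains a lift $x^0$. Let
\[
V=\{\omega\in V_{A_1}\cap\dots\cap V_{A_d}:\langle\omega,\log_J\Lambda\rangle=0\}.
\]
This subspace of $H^0(C_L,\Omega^1)$ has codimension at most $m$. For $\omega\in V$, let $F_j$ be its primitive on $A_j$, and consider the integral
\[
G_\omega(x)=\sum_{j=1}^d\bigl(F_j(x_j)-F_j(x^0_j)\bigr).
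\]
If $x\in U$ is another lift, then the class $[\sum x_j-\sum x_j^0]$ lies in $\Lambda$. By Proposition~\ref{prop:stoll}, $G_\omega(x)=0$ for all $\omega\in V$.

Suppose that the lift $x$ of $D$ is not isolated among the common zeros of the $G_\omega$ over $\C_p$. Then there is a nonconstant arc $\gamma\in C^d(\C_p[[T]])$ with $\gamma(0)=x$ on which all the $G_\omega$ vanish. Let $X\subset C^{(d)}_{\C_p}$ be the Zariski closure of the image of $\gamma$. It is irreducible, has positive dimension, and contains $D$. Put
\[
\beta=\Bigl[\sum\nolimits_j\gamma_j-D\Bigr]\in J(\C_p[[T]]),
\]
and let $B$ be the smallest abelian subvariety containing $\beta$. Then $[D'-D]\in B$ for all $D'\in X$. If $B=0$, this shows that $D$ is $m$-exceptional.

Otherwise, let $\lambda$ be the formal logarithm of $\beta$. For $\omega\in V$ we have
\[
d\langle\omega,\lambda\rangle=\beta^*\omega=\gamma^*dG_\omega=0.
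\]
So the coefficients of $\lambda$ lie in the annihilator of $V$, which has dimension at most $m$. Proposition~\ref{prop:ax} gives
\[
\dim B+1\le\trdeg\C_p(\beta)+\trdeg\C_p(\lambda)\le\dim X+m.
\]
Thus $D$ is $m$-exceptional in this case too, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $C^{(d)}(K)$ contains a point $D_0$. Apply Theorem~\ref{thm:local} with $\Lambda=J(K)$ and $k=K_v$. For (1) take any place $v$ above $2$, and note that $r$-exceptional points are $(r+2d)$-exceptional. For (2) take the given place.

The exceptional points do not depend on whether one works over $\overline K$ or over $\C_p$, because every abelian subvariety of $J_{\C_p}$ is defined over $\overline K$.
\end{proof}

\subsection{Curves with few exceptional points}

The second part of Corollary~\ref{cor:main} is a quantitative counterpart of Frey's theorem \cite{Frey}, by which $C^{(d)}(K)$ is finite when the gonality exceeds $2d$. We use the same device as Frey and Abramovich--Harris \cite{AH}, namely adding up the divisors of a family to produce a linear system.

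\begin{proof}[Proof of Corollary~\ref{cor:main}]
Put $m=r+2d$. In (1), the only possibilities in Definition~\ref{def:exc} are $B=0$ and $B=J$. The second would require $d>g-m$, which is excluded by the rank hypothesis. So the $m$-exceptional points are exactly the divisors with $h^0(D)\ge2$. Isolated closed points have $h^0(D)=1$ by definition.

For (2), suppose that $D$ is $m$-exceptional. Choose $B$ and an irreducible subvariety $X\ni D$ with $[X-D]\subset B$ and $\dim X>\max(0,\dim B-m)$. Then
\[
\dim X^{m+1}\ge\dim X+m>\dim B.
\]
Hence the map $X^{m+1}\to B$ given by $(D_i)\mapsto\sum_i[D_i-D]$ has a fiber of positive dimension. The addition map $X^{m+1}\to C^{((m+1)d)}$ is finite, so some divisor of degree $(m+1)d$ moves in a linear system. This contradicts the hypothesis on the gonality. Thus there are no $m$-exceptional points. In particular $m\le g-d$, and Theorem~\ref{thm:main}(1) applies.
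\end{proof}

\subsection{Torsion points}

Taking for $\Lambda$ the torsion subgroup in Theorem~\ref{thm:local}, we obtain a statement with no hypothesis on the Mordell--Weil rank.

\begin{Cor}\label{cor:torsion}
Let $C$ be defined over a finite extension $k$ of $\Q_p$, let $g\ge3d$, and let $D_0$ be a $k$-rational divisor of degree $d$. The number of $D\in C^{(d)}(k)$ such that $[D-D_0]$ is torsion and $D$ is not $2d$-exceptional is at most $c(d,p,[k:\Q_p])\,g^{\kappa(d)}$.
\end{Cor}

\begin{Rem}
The exponent in Corollary~\ref{cor:torsion} cannot be smaller than $d$. Take a hyperelliptic curve whose branch points are algebraically independent elements of $\Q_p$. Its Jacobian is geometrically simple. The $\binom{2g+2}{d}$ sums of $d$ distinct Weierstrass points have $h^0=1$, and their classes differ by $2$-torsion.

We do not expect $\kappa(d)$ to be optimal. Its exponential growth in $d$ comes from the product $SM$ in Lemma~\ref{lem:rolle}.
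\end{Rem}

\subsection{Comparison with earlier estimates}\label{sec:comparison}

Siksek \cite{Siksek} developed Chabauty's method for $C^{(d)}$ as a criterion for determining the rational points of a given curve. Park's bound \cite{Park}, for good reduction and $r\le g-d$, needs a tropical transversality hypothesis \cite{GM}, as well as an assumption on the positive-dimensional components of the Chabauty locus. Theorem~\ref{thm:zeros} dispenses with the first hypothesis, and Theorem~\ref{thm:main}(2) replaces the second by the geometric condition of Definition~\ref{def:exc}.

Under the same two hypotheses, Vemulapalli and Wang \cite{VW} state a uniform bound of order $g^4$ for $d=2$, $K=\Q$ and $r\le g-4$. Our bound for $d=2$ has order $g^6$ and requires $r\le g-6$, but it is unconditional.

Caro and Pasten \cite{CP} gave an unconditional Coleman-type bound for surfaces in abelian varieties of rank at most one; see also \cite{BC}. For $C^{(2)}$ in arbitrary genus it requires a prime $p>(8g-10)^g$ of good reduction at which the Jacobian remains geometrically simple. The bound depends on this prime, and hence on the curve.

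The bounds obtained by Diophantine approximation hold in every rank, and exclude only the linear systems and the translates of abelian subvarieties. In these two respects they are stronger than Theorem~\ref{thm:main}. However, R\'emond's explicit bound \cite{Remond00} depends on the height of $J$, and the uniform bounds of \cite{GGK,HLY} are not explicit in $g$. The explicit bound of \cite{YYZ} concerns $d=1$ only. To our knowledge, Theorem~\ref{thm:main} is the first unconditional bound of the form \eqref{eq:shape} for any $d\ge2$.

Finally, Binyamini, Cluckers and Novikov \cite{BCN} proved counting theorems for Pfaffian and Noetherian functions over $\C((t))$, by viewing systems of equations as one-parameter deformations of complex systems. That interpretation is not available over $\C_p$, where Lemma~\ref{lem:rolle} takes its place.

\section{A growth lemma}\label{sec:growth}

The term $\log_2\nu(b)$ in \eqref{eq:growth} reflects the fact that differentiation may decrease $p$-adic absolute values. It can be removed at the cost of shrinking the domain. The argument is a variant of Borel's lemma from Nevanlinna theory.

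\begin{Lem}\label{lem:growth}
Let $S,M\ge1$ and $0<\delta\le1$. Let $\nu\colon(-\infty,\sigma)\setminus\Q\to[1,\infty)$ be a nondecreasing function satisfying \eqref{eq:growth} for all irrational $a<b<\sigma$. Then there is an irrational $a_0\in(\sigma-\delta,\sigma)$ with
\[
\nu(a_0)\le4SM+\frac{8S}{\delta}\log_2\frac{128SM}{\delta}.
\]
\end{Lem}

\begin{proof}
Choose $a_0\in(\sigma-\delta,\sigma-3\delta/4)$ such that all the numbers
\[
a_i=a_0+\tfrac{\delta}{2}(1-2^{-i})
\]
are irrational. They are less than $\sigma-\delta/4$, so the sequence $\nu(a_i)$ is bounded. Hence there is a least $i\ge0$ with $\nu(a_{i+1})<4\nu(a_i)$.

Put $\nu_0=\nu(a_0)$ and $x=\nu(a_i)/\nu_0$, so that $x\ge4^i$. Since $a_{i+1}-a_i=\delta\,2^{-i-2}$, the inequality \eqref{eq:growth} gives
\[
x\nu_0\le2SM+\frac{4S\sqrt x}{\delta}\bigl(\log_2(4M\nu_0)+\log_2x\bigr).
\]
Divide by $x\ge1$ and use $\log_2x\le2\sqrt x$. With $H=8S/\delta$ we obtain
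\[
\nu_0\le2SM+\frac H2\log_2(16M\nu_0)\le2SM+\frac H2\log_2(16MH)+\frac{\nu_0}{2},
\]
where the second step uses $\log_2(\nu_0/H)\le\nu_0/H$. Therefore $\nu_0\le4SM+H\log_2(16MH)$, which is the assertion.
\end{proof}

\end{document}
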